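\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.1cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V_L}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Inertial correction to Darcy's law for the Navier-Stokes equations with prescribed flux or pressure drop in a random bed of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

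\begin{abstract}
\noindent
A viscous incompressible fluid is driven through a network of pipes packed with a Poisson bed of fixed spheres. The volume fraction $\phi$ and the particle Reynolds number $\Rey$ are below a universal constant, are otherwise unrelated, and stay fixed while the size of the network tends to infinity. We prove that, almost surely, all steady weak solutions of the Navier-Stokes equations obey a nonlinear filtration law, in which the Stokes drag is multiplied by
$$1+3\int_0^1 c^2\sqrt{\tfrac92\phi+\tfrac14\Rey^2c^2}\;dc,$$
up to a remainder of higher order. This establishes the formula predicted by Kaneda in 1986, and with it the transition from the cubic law of weak inertia to the quadratic law of Forchheimer. For a prescribed pressure drop, the law also governs the long-time averages of all Leray-Hopf solutions. The proof rests on a flux carrier that satisfies a Leray-Hopf inequality uniformly in the size of the bed, although the bed contains arbitrarily large voids and clusters.

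\smallskip\noindent
{\bf AMS Subject Classification:} 76M50, 76S05, 76D05, 35B27, 60G55.\\
{\bf Keywords:} incompressible fluids, stochastic homogenization, nonlinear filtration, perforated domain.
\end{abstract}

\tableofcontents

\section{Introduction}

The relation between the flux and the pressure drop in a packed pipe is the basic constitutive law of filtration. The standard model of a dilute packing is a random array of fixed spheres, with volume fraction $\phi$. Let $\Rey$ be the Reynolds number built on the mean velocity and on the radius of one sphere, and let $\mathcal D$ be the mean force on a sphere divided by the Stokes drag. Formal asymptotics distinguish three regimes:

\noindent$\bullet$ In the \emph{Darcy regime} $\Rey\to0$ the law is linear. The spheres screen the flow at distance $\phi^{-1/2}$, and $\mathcal D\approx1+\frac{3}{\sqrt2}\phi^{1/2}$ \cite{Brinkman,Childress,Hinch,Howells}.

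\noindent$\bullet$ In the \emph{weak inertia regime} $\Rey\ll\phi^{1/2}$ the pressure drop acquires a term that is cubic in the flux \cite{HKL,MA}.

\noindent$\bullet$ In the \emph{Forchheimer regime} $\phi^{1/2}\ll\Rey\ll1$ each sphere has a wake, and Oseen's correction $\mathcal D\approx1+\frac38\Rey$ \cite{Oseen} produces a quadratic term, as in the empirical law of \cite{Forchheimer}.

\noindent
Kaneda \cite{Kaneda} derived formally a single expression that covers the three regimes. It can be written as
\begin{equation}\label{kaneda}
\mathcal D\approx1+\K(\Rey),\qquad \K(t)\doteq3\int_0^1c^2\sqrt{\kappa^2+\tfrac14t^2c^2}\;dc,\qquad\kappa^2\doteq\tfrac92\phi .
\end{equation}

Most of the rigorous theory concerns linear friction. The laws of Brinkman and Darcy have been derived for periodic or separated particles \cite{Allaire,DGR} and for random ones \cite{Giunti,GH,HJ}, also with vanishing viscosity \cite{Hofer,HH}. Recently H\"ofer, Mecherbet and Sperone \cite{HMS} obtained Brinkman's term for the steady Navier-Stokes equations in a junction of pipes, for any fixed flux or pressure drop. In these works $\phi$ and $\Rey$ vanish in the limit. The scaling of \cite{HMS} corresponds to $\Rey\sim\phi^{1/2}$, the centre of the crossover in \eqref{kaneda}, and it captures the leading term $\mathcal D=1$. At fixed volume fraction, Darcy's law for Stokes flow in random media goes back to \cite{BK}; see also \cite{DG} for the dilute expansion in the related linear problem of sedimentation. Nonlinear filtration laws have been justified for periodic media \cite{BMM,MM}, where a small pore Reynolds number makes the cell problem uniquely solvable. We know of no proof of \eqref{kaneda}, or of any inertial correction for a random medium of fixed volume fraction.

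The obstruction is that a large random bed is not a small-data problem, however small $\Rey$ may be. If the domain has size $L$ in units of the radius, the macroscopic Reynolds number is $L\,\Rey$. The bed contains voids and clusters whose diameters diverge with $L$, so even the local Reynolds numbers are unbounded, and no uniqueness theorem applies. For a prescribed flux, the classical Leray-Hopf extension \cite{Hopf,Galdi} gives bounds that are exponential in $L\,\Rey$, and the contradiction argument of \cite{HMS} requires the macroscopic data to be fixed.

Our main results, Theorems \ref{main} and \ref{unsteady}, prove \eqref{kaneda} in a full neighbourhood of the origin of the $(\phi,\Rey)$-quadrant, for every weak solution, with the limit $L\to\infty$ taken first. The argument has three steps:
\begin{itemize}
\item[(a)] Construction of stationary correctors from one-particle and two-particle terms, in a medium with both drift and friction.
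\item[(b)] Modification of the correctors around voids and clusters. The resulting flux carrier satisfies a Leray-Hopf inequality everywhere, so that every solution is close to it in energy.
\item[(c)] Testing of the equations with a second carrier, built for the reversed drift. The energy error from step (b) is as large as the correction $\K$, but here it enters only through products with other small quantities.
\end{itemize}
The linear operator in (a) is the one of Kaneda's formal calculation, and the two-particle ansatz is close to the refined approximation of H\"ofer and Jansen \cite{HJ} for Stokes flow. Step (b) uses Hopf's logarithmic cutoff \cite{Hopf} on each cluster. Its cost is exponential in the size of the cluster, and is paid for by the probability of that cluster. Step (c) is a form of the reciprocal theorem.

Section \ref{setting} describes the model and states the results. Section \ref{prelim} contains steps (a) and (b), and Section \ref{proofs} contains the uniform bounds and step (c). The estimates for a single particle and the facts about Poisson integrals are collected in the Appendix.

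\section{Presentation of the problem and main results}\label{setting}

\subsection{The network of pipes}

We put $\T_L\doteq\R^3/L\mathbb Z^3$ for $L\in\mathbb N$, and identify $\T_L$ with the cube $[-L/2,L/2)^3$. Let $\Omega\subset\T_1$ be open and connected, with smooth and possibly empty boundary. This includes the whole torus, periodic pipes, and periodic or closed networks of pipes with any number of junctions. Let $\mathcal H$ be the space of divergence-free fields in $L^2(\Omega;\R^3)$ with zero normal trace, $\mathbb P$ the orthogonal projection onto $\mathcal H$, and $\mathcal H_c\doteq\mathcal H\cap C_c^\infty(\Omega)$.

We fix a force $f\in C^\infty(\overline\Omega;\R^3)$ and curl-free fields $g_1,\dots,g_M\in C^\infty(\overline\Omega;\R^3)$ such that $\mathbb Pg_1,\dots,\mathbb Pg_M$ are linearly independent. Typically $g_k$ is the gradient of a function with a unit jump across a cross-section of one pipe. Then $\int_\Omega u\cdot g_k$ is the flux of $u\in\mathcal H$ through that section, and a force $p_kg_k$ imposes a pressure drop. For a function $G$ on $\T_1$ we write $G_L(x)\doteq G(x/L)$.

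\subsection{The perforated domain}

The radius of the particles, the viscosity and the density are equal to one. Let $\Pi$ be a Poisson process of intensity $n>0$ in $\R^3$, and
$$\phi\doteq\tfrac43\pi n,\qquad\kappa^2=6\pi n=\tfrac92\phi .$$
The bed $K_L\subset\T_L$ is the union of the closed unit balls centred at the points of $\Pi_L\doteq\Pi\cap[-L/2,L/2)^3$. The balls may overlap each other and the walls. We denote by $\av{\cdot}$ the mean value over $\T_L$, and we put $\|\cdot\|_q\doteq\av{|\cdot|^q}^{1/q}$. Norms written $\|\cdot\|_{L^q}$ or $\|\cdot\|_{H^1}$ are not normalized.

\subsection{The fluid flow equations}

We study the system
\begin{equation}\label{NS}
-\Delta v+(v\cdot\nabla)v+\nabla q=\Big(f+\sum_{k=1}^Mp_kg_k\Big)_L,\qquad\nabla\cdot v=0\qquad\text{in }L\Omega\setminus K_L,
\end{equation}
with the no-slip condition on the walls and on the particles. Let $\V$ be the space of divergence-free fields in $H^1(\T_L;\R^3)$ that vanish almost everywhere on $K_L$ and outside $L\Omega$.

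\begin{definition}
A pair $(v,p)\in\V\times\R^M$ is a \textbf{weak solution} of \eqref{NS} if
\begin{equation}\label{weak}
\av{\nabla v:\nabla\varphi}+\av{(v\cdot\nabla)v\cdot\varphi}=\av{(f+\textstyle\sum_kp_kg_k)_L\cdot\varphi}\qquad\forall\varphi\in\V .
\end{equation}
In the \textbf{prescribed pressure drop problem}, $p$ is given. In the \textbf{prescribed flux problem}, $p$ is unknown and the numbers $\av{v\cdot(g_k)_L}=F_k$ are given. The data do not depend on $L$.
\end{definition}

\subsection{Assumptions and main results}

The size of the data is measured through the linear Darcy problem
\begin{equation}\label{darcy}
\kappa^2U_0=\mathbb P\big(f+\textstyle\sum_kp^0_kg_k\big),
\end{equation}
where either $p^0=p$, or $p^0$ is determined by $\int_\Omega U_0\cdot g_k=F_k$. The field $U_0$ is smooth in $\overline\Omega$. We discard the trivial case $U_0=0$ and set
$$\Rey\doteq\|U_0\|_{L^\infty(\Omega)},\qquad s\doteq\Rey+\kappa,\qquad\mathcal E\doteq s^2+\Rey\,s^{1/2}.$$
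Note that $\K(\Rey)$ is comparable to $s$, whereas $\mathcal E\le2s^{3/2}$ for $s\le1$.

\begin{theorem}\label{main}
For every $\eps>0$ there are $s_0,C>0$, depending only on $\eps$, such that the following holds almost surely, for both problems, whenever $s\le s_0$.
\begin{itemize}
\item[(i)] For all large $L$ a weak solution exists, and every weak solution satisfies $\|\nabla v\|_2\le C\kappa\,\Rey$.
\item[(ii)] For any choice of weak solutions $(v^L,p^L)$, the sequence $(v^L(L\,\cdot),p^L)$ is bounded in $L^{3/2}(\Omega)\times\R^M$. Every weak accumulation point $(u,p)$ satisfies $u\in\mathcal H$ and $\|u-U_0\|_{L^2(\Omega)}\le Cs^{1-\eps}\Rey$. Moreover,
\begin{equation}\label{law}
\left|\int_\Omega\Big(\kappa^2u+\kappa^2\K(|u|)u-f-\sum_kp_kg_k\Big)\cdot Z\right|\le C\kappa^2\,\Rey\;s^{-\eps}\mathcal E\,\|Z\|_{L^\infty(\Omega)}
\end{equation}
for all $Z\in\mathcal H\cap C^\infty(\overline\Omega)$. The same estimate holds with $\K(|U_0|)U_0$ in place of $\K(|u|)u$.
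\end{itemize}
\end{theorem}

Since steady flows may be unstable in the large voids, it is natural to ask whether unsteadiness can change the law. Add $\partial_tv$ to the left-hand side of \eqref{NS}, with $p$ given. A \emph{Leray-Hopf solution} is a field $v\in L^2_{\rm loc}([0,\infty);\V)$, weakly continuous in $L^2$, that satisfies the weak formulation and the energy inequality on every interval $[0,T]$. A \emph{mean flow} is a weak accumulation point in $\V$ of $T^{-1}\int_0^Tv\,dt$ as $T\to\infty$.

\begin{theorem}\label{unsteady}
For the prescribed pressure drop problem, Theorem \ref{main}(ii) remains true if each $v^L$ is a mean flow of a Leray-Hopf solution with arbitrary initial datum.
\end{theorem}

\begin{remark}
Consider a straight pipe $\Omega=\Theta\times(\R/\mathbb Z)$, or the whole torus. Let $f=0$, let $M=1$ with $g_1$ the axial unit vector, and prescribe the mean velocity $\Rey$. Taking $Z=g_1$ we obtain, almost surely,
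$$\limsup_{L\to\infty}\left|\frac{p^L}{6\pi n\,\Rey}-1-\K(\Rey)\right|\le\frac{C}{|\Omega|}\,s^{-\eps}\mathcal E,$$
which is \eqref{kaneda}. Expanding $\K$ gives
$$\K(\Rey)-\K(0)\sim\frac{\sqrt2}{40}\,\frac{\Rey^2}{\phi^{1/2}}\quad(\Rey\ll\phi^{1/2}),\qquad\K(\Rey)\sim\frac38\,\Rey\quad(\Rey\gg\phi^{1/2}).$$
If $\Rey\ge\phi^\gamma$ for some $\gamma<3/4$, and $\eps$ is small, the remainder is $o(\K(\Rey)-\K(0))$ as $s\to0$. Both the cubic and the quadratic laws are therefore resolved. At $\gamma=3/4$ the inertial term is only of order $\phi$. We do not claim that $\mathcal E$ is optimal: the next formal terms are of order $\phi\log\phi$ and $\Rey^2\log\Rey$ \cite{Childress,PP}.
\end{remark}

\section{Preliminary results}\label{prelim}

From now on $\eps$ is below a small absolute constant and $s\le s_0(\eps)$. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $\eps$, and $A\lessapprox B$ if $A\lesssim s^{-c\eps}B$ with $c$ absolute. Since $\eps$ is arbitrary, it suffices to prove the estimates of Theorem \ref{main}(ii) with $\lessapprox$. We put
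$$\lambda\doteq|\log s|,\qquad\Lambda\doteq s^{-1/2-\eps}.$$
We use the ergodic theorem in the following form \cite[Chapter 7]{JKO}. If $G$ is an integrable stationary function of $\Pi$, and $\chi$ is continuous or the indicator of a box, then $\av{\chi_LG}\to\E G\int\chi$ almost surely. The same holds for stationary sums over $\Pi$ or over a lattice. It will be applied only countably many times.

\subsection{Hardy and Poincar\'e inequalities, and macroscopic fields}

\begin{lemma}\label{poincare}
Almost surely, for large $L$, every $\varphi\in H^1(\T_L)$ that vanishes on $K_L$ satisfies
\begin{equation}\label{hardy}
\left\|\frac{\mathbf 1_{\{0<\dist(\cdot,K_L)\le1\}}\,\varphi}{\dist(\cdot,K_L)}\right\|_2\lesssim\|\nabla\varphi\|_2,\qquad
\|\varphi\|_{3/2}+L^{-1/3}\|\varphi\|_2\le C(n)\|\nabla\varphi\|_2 .
\end{equation}
If $\varphi^L$ are such functions and $\varphi^L(L\,\cdot)\rightharpoonup\bar\varphi$ in $L^{3/2}$ along a subsequence, then
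\begin{equation}\label{sharp}
\kappa\|\bar\varphi\|_{L^2(\T_1)}\lesssim\limsup\|\nabla\varphi^L\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
We argue as in \cite{Hajlasz}. Let $\mathcal M$ be the maximal function of $|\nabla\varphi|$. By \cite[Lemma 7.16]{GT}, for almost every $x$ and every $t>0$,
$$|B(x,t)\cap K_L|\,|\varphi(x)|\lesssim t^3\int_{B(x,t)}|x-y|^{-2}|\nabla\varphi(y)|\,dy\lesssim t^4\mathcal M(x).$$
Let $t_0=\dist(x,K_L)$. If $t_0\le1$, the choice $t=2t_0$ gives $|\varphi|\lesssim t_0\mathcal M$, and the maximal theorem yields the first estimate.

In general, $t=t_0+2$ gives $|\varphi|\lesssim(1+t_0)^4\mathcal M$. Let $\rho(x)$ be the maximum, over the eight octants with vertex $x$, of the distance from $x$ to the points of $\Pi$ in that octant. It is stationary with finite moments, and $t_0\le2\rho$ once $\Pi_L\neq\emptyset$. The ergodic theorem bounds $\|(1+\rho)^4\|_6$, and H\"older's inequality then bounds $\|\varphi\|_{3/2}$. Interpolation with $\|\varphi\|_6\lesssim L\|\nabla\varphi\|_2+\|\varphi\|_{3/2}$ bounds $\|\varphi\|_2$.

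Let $\mu$ be the uniform probability measure on the unit sphere. Since $\nabla\Delta^{-1}\mu\in L^2(\R^3)$, the isometry \eqref{iso} gives a stationary field $\tau$ with $\sum_{y\in\Pi}\mu(\cdot-y)=n+\nabla\cdot\tau$ and $\E|\tau|^2\lesssim n$. Test this identity with $G_L\varphi^L$, where $G$ is smooth and supported in the open unit cube. The sum over $\Pi$ drops out, and the term containing $\nabla G_L$ is $O(L^{-2/3})\|\nabla\varphi^L\|_2$. Hence $n|\int G\bar\varphi|\lesssim n^{1/2}\|G\|_{L^2}\limsup\|\nabla\varphi^L\|_2$, which is \eqref{sharp}.
\end{proof}

\begin{lemma}\label{approx}
For $Z\in\mathcal H\cap C^\infty(\overline\Omega)$ there are $Z_i\in\mathcal H_c$ such that $Z_i\to Z$ in $L^3(\Omega)$, $\limsup\|Z_i\|_{L^\infty}\le\|Z\|_{L^\infty}$, and $\int_\Omega(Z_i-Z)\cdot g_k=0$ for all $k$.
\end{lemma}

\begin{proof}
Let $\chi_i$ be a function of the distance to $\partial\Omega$ that cuts off a layer of width $1/i$. As $Z$ is tangent to $\partial\Omega$, the functions $\nabla\cdot(\chi_iZ)=\nabla\chi_i\cdot Z$ are uniformly bounded, so they tend to zero in $L^4$. Bogovskii's operator \cite[Section III.3]{Galdi} removes this divergence with a field in $C_c^\infty(\Omega)$ that tends to zero in $W^{1,4}\subset L^\infty$. The fluxes are restored by adding vanishing multiples of $M$ fixed elements of $\mathcal H_c$.
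\end{proof}

\subsection{Oseen-Brinkman correctors}

Let $b,e\in\R^3$ with $|b|\le2\,\Rey$ and $|e|\le2$, and let $\delta\in\{s^2,s\}$. Let $\theta$ be smooth and radial with values in $[0,1]$, equal to $0$ for $|k|\le\delta$ and to $1$ for $|k|\ge2\delta$. With $P(k)=I-k\otimes k/|k|^2$ and $\hat\mu(k)=\sin|k|/|k|$, define real matrix kernels by
\begin{equation}\label{kernels}
\hat\psi\doteq\frac{6\pi\hat\mu P}{|k|^2},\qquad
\hat W\doteq\frac{6\pi\hat\mu\,\theta P}{|k|^2+ib\cdot k+\kappa^2},\qquad
\hat a\doteq\frac{ik\times\hat W}{|k|^2},\qquad R\doteq\psi-W .
\end{equation}
Here $\psi$ is the Stokes flow of a translating sphere. It is even, it equals $I$ on the unit ball $B_1$, and $|\psi|+(1+|x|)|\nabla\psi|\lesssim(1+|x|)^{-1}$. The kernels $a$ and $W=\curl a$ decay rapidly, and $\int W=0$. They are estimated in Lemma \ref{kernel}.

Two choices of the parameters are needed:
\begin{itemize}
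\item the \emph{direct} choice: $b=\Rey\,e$ and $\delta=s^2$;
\item the \emph{adjoint} choice: $b$ and $e$ are unrelated and $\delta=\delta_*$, where $\delta_*\doteq s^2$ if $\Rey\le\kappa$ and $\delta_*\doteq s$ otherwise.
\end{itemize}
Distinguishing the cases $\Rey\le\kappa$ and $\Rey>\kappa$ in \eqref{W1}, we find for both choices
\begin{equation}\label{amplitude}
|e|^2\|W\|_{H^1}^2\lesssim\lambda/s,\qquad\text{and also}\qquad s\,\delta_*^{1/2}\le2\mathcal E .
\end{equation}

With the compensated Poisson integrals $I_1,I_2$ of Section \ref{poisson}, we associate to a matrix kernel $G$ the stationary fields
$$J_1[G](x)\doteq I_1\big(G(x-y)e\big),\qquad J_2[G](x)\doteq I_2\big(G(x-y)W(y-y')e\big),$$
where $y,y'$ are the integration variables. Since $n\|W\|_{L^2}^2\lesssim\kappa$, \eqref{iso} gives
\begin{equation}\label{J}
\E|J_1[G]|^2\lesssim n\|G\|_{L^2}^2,\qquad\E|J_2[G]|^2\lesssim n\kappa\|G\|_{L^2}^2 .
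\end{equation}
The \emph{corrector} $X$ and its potential $A$ are
$$X\doteq e-J_1[W]+J_2[W]=e+\curl A,\qquad A\doteq-J_1[a]+J_2[a].$$
For $D\subset\R^3$ put $N_D(A)^2\doteq s^4\|A\|_{L^2(D)}^2+\|\nabla A\|_{H^1(D)}^2$. Tile $\R^3$ by a lattice of cubes $Q$ of volume $s^{-\eps}/n$. We call $Q$ \emph{bad} if it contains no entire particle or if $N_Q(A)>\Lambda$.

\begin{proposition}\label{corrector}
For both choices of the parameters the following holds.
\begin{itemize}
\item[(i)] $\E|\nabla X|^2+\E|X-e|^4\lesssim n$.
\item[(ii)] There are square-integrable stationary fields $q,\sigma$ and a stationary measure $\mathfrak f$, carried by the surfaces of the particles, such that
\begin{equation}\label{eqX}
-\Delta X+(b\cdot\nabla)X+\nabla q+\mathfrak f=\kappa^2e+\nabla\cdot\sigma,\qquad\E|\sigma|^2\lesssim n\delta .
\end{equation}
\item[(iii)] Let $r$ be the restriction to $B_1$ of the corrector of $\Pi\cup\{0\}$. Then $\E\|r\|_{H^1(B_1)}^2+\E\|r\|_{H^1(B_1)}^4\lessapprox s^2$.
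\item[(iv)] There is a smooth lattice-stationary function $\zeta$ with values in $[0,1]$, vanishing on the bad cubes, such that $|\nabla\zeta|\lesssim s^2$, $|\nabla^2\zeta|\lesssim s^4$ and
$$\E N_Q((1-\zeta)A)^2+\E N_Q((1-\zeta)A)^4\lesssim s^2 .$$
For a ball $B$ of radius $4$, each moment of $N_B(A)$ is bounded by a constant depending only on its order.
\end{itemize}
\end{proposition}

\begin{proof}
\underline{Proof of (i).} By \eqref{W1}, the norm of $W$ in $L^\beta(n\,dy)$ is $\lesssim n^{1/4}$ for $2\le\beta\le4$, and $\lesssim1$ for all $\beta\ge2$. Thus \eqref{J} and Lemma \ref{moments} give
\begin{equation}\label{JW}
\E|\nabla J_1[W]|^2+\E|J_1[W]|^4\lesssim n,\qquad\E|\nabla J_2[W]|^2\lesssim n\kappa,\qquad\E|J_2[W]|^4\lesssim n^2 .
\end{equation}

\underline{Proof of (ii).} Put $\hat\omega\doteq6\pi(1-\theta)\hat\mu$, and regard scalar kernels as multiples of $I$. By \eqref{kernels},
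$$(-\Delta+b\cdot\nabla)W+\nabla q_0=6\pi\mu-\omega-\kappa^2W,$$
with $q_0\in L^2$ rapidly decaying. Define
$$\mathfrak f\doteq6\pi\sum_{y\in\Pi}\mu(\cdot-y)\Big(e-\sum_{y'\in\Pi\setminus\{y\}}W(y-y')e\Big)=\kappa^2e+J_1[6\pi\mu-\kappa^2\mu*W]-J_2[6\pi\mu].$$
The second equality follows from \eqref{I} and $\int W=0$. Adding the two identities shows that the left-hand side of \eqref{eqX} equals $\kappa^2e+\mathfrak h$, where
\begin{equation}\label{h}
\mathfrak h\doteq J_1[h_1]-J_2[h_2],\qquad h_1\doteq\omega+\kappa^2(W-\mu*W),\qquad h_2\doteq\omega+\kappa^2W .
\end{equation}
By Plancherel's identity, \eqref{symbols} and $|1-\hat\mu|\lesssim\min\{|k|^2,1\}$,
$$\|\nabla\Delta^{-1}h_1\|_{L^2}^2\lesssim\delta+\kappa^4,\qquad\|\nabla\Delta^{-1}h_2\|_{L^2}^2\lesssim\delta+\kappa .$$
We take $\sigma\doteq J_1[\nabla\Delta^{-1}h_1]-J_2[\nabla\Delta^{-1}h_2]$, and conclude by \eqref{J} and $\kappa^2\le\delta$.

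\underline{Proof of (iii).} Let $V\doteq e-J_1[W](0)$. By \eqref{I}, adding the point $0$ changes $X(x)$ by $-W(x)V+I_1(W(x-y)W(y)e)$. Since $W=I-R$ on $B_1$,
\begin{equation}\label{r}
r(x)=-I_1\big((W(x-y)-W(-y))e\big)+J_2[W](x)+R(x)V+I_1\big(W(x-y)W(y)e\big).
\end{equation}
Up to constants, the second moments of these four terms in $H^1(B_1)$ are bounded by
$$n\|\nabla W\|_{L^2}^2,\qquad n\kappa\|W\|_{H^1}^2,\qquad s^2\lambda^2,\qquad n\big(\|W\|_{L^4}^4+\|W\|_{L^\infty}^2\|\nabla W\|_{L^2}^2\big).$$
Each is $\lessapprox s^2$. By Lemma \ref{moments}, every higher moment of $\|r\|_{H^1(B_1)}$ is bounded. Interpolating between the second moment and a high one bounds the fourth.

\underline{Proof of (iv).} The assertion on $N_B(A)$ follows from Lemma \ref{moments} and \eqref{W3}. The same lemma, with \eqref{amplitude} and $n|Q|=s^{-\eps}$, gives
$$(\E N_Q(A)^m)^{1/m}\le C_m\lambda^{1/2}s^{-1/2-\eps/2}\qquad\text{for every even }m.$$
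The probability that $Q$ contains no particle is at most $\exp(-s^{-\eps}/2)$. By Markov's inequality, the probability that $Q$ is bad is therefore smaller than any power of $s$.

Let $\zeta$ be a mollification, at scale $s^{-2}$, of the indicator of the points at distance more than $s^{-2}$ from the bad cubes. By a union bound, the probability that $\zeta\not\equiv1$ on $Q$ is also smaller than any power of $s$. Since $N_Q((1-\zeta)A)\lesssim N_Q(A)$, the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

The filtration law comes from the following two averages.

\begin{proposition}\label{averages}
Let $X$ be a direct corrector with parameters $b,e$, and let $X^*$ be an adjoint corrector with parameters $-b,e^*$. Stars denote the objects attached to $X^*$. Then
\begin{gather}
\Big|\E\big[\nabla X:\nabla X^*+(b\cdot\nabla)X\cdot X^*+\sigma:\nabla X^*+\sigma^*:\nabla X\big]-\kappa^2\big(1-\K(|b|)\big)e\cdot e^*\Big|\lessapprox ns^2,\label{bilinear}\\
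\big|\E\big[((X-e)\cdot\nabla)X\cdot(X^*-e^*)\big]\big|\lesssim ns^{1/2}.\label{trilinear}
\end{gather}
\end{proposition}

\begin{proof}
Multiply the equation \eqref{eqX} for $X^*$ by $X$ and take expectations. By stationarity we may integrate by parts, and the Mecke formula evaluates the term containing $\mathfrak f^*$. The expectation in \eqref{bilinear} then equals
$$\kappa^2e\cdot e^*-\kappa^2\,\E\Big[V^*\cdot\int r\,d\mu\Big]-\E[\mathfrak h\cdot X^*].$$
The integrals $I_1$ and $I_2$ are centred and orthogonal. So \eqref{h}, \eqref{J} and \eqref{symbols} give
$$|\E[\mathfrak h\cdot X^*]|\lesssim n\int|\hat h_1||\hat W^*|+n\kappa\|h_2\|_{L^2}\|W^*\|_{L^2}\lesssim n(s^2+\kappa^2)+n\kappa^{1/2}(s^3+\kappa^{3/2})\lesssim ns^2 .$$
In the same way, with $\bar R\doteq\int R\,d\mu$, formula \eqref{r} gives
$$\Big|\E\Big[V^*\cdot\int r\,d\mu\Big]-e^*\cdot\bar Re\Big|\lesssim n\int|\hat W^*||1-\hat\mu||\hat W|+\kappa|\bar R|+n\|W^*\|_{L^3}\|W\|_{L^3}^2\lessapprox s^2 .$$
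Now \eqref{bilinear} follows from \eqref{W4}.

In \eqref{trilinear}, every term that contains some $J_2$ is $O(n\kappa^{1/2})$, by \eqref{JW} and H\"older's inequality with exponents $4,2,4$. By \eqref{iso}, the remaining term is $-n\int(We\cdot\nabla)We\cdot W^*e^*$. Replacing the differentiated factor by $\psi e$ changes the integral by at most $C\|W\|_{L^4}\|\nabla R\|_{L^2}\|W^*\|_{L^4}\lesssim s^{1/2}$. We then replace the two other factors by $\psi e$ and $\psi e^*$. This costs $O(s^{1/2})$, by \eqref{W2} and H\"older's inequality with exponents $6,\frac{12}7,4$. Finally $\int(\psi e\cdot\nabla)\psi e\cdot\psi e^*=0$, because the integrand is odd.
\end{proof}

\subsection{Construction of a flux carrier}

Let $Y,Z\in\mathcal H_c$ be bounded by $2$, and put $U\doteq\Rey\,Y$. Divide the unit cube into cubes $O_j$ of small side $h$ and centre $x_j$. Take $\chi_j\in C_c^\infty(O_j;[0,1])$ equal to one on the concentric cube of side $h(1-h)$. Let $X_j$ be the direct corrector with $b_j=U(x_j)$ and $e_j=Y(x_j)$. Let $X_j^*$ be the adjoint corrector with drift $-b_j$ and $e_j^*=Z(x_j)$. Define on $\T_L$
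$$y\doteq Y_L+\curl\sum_j(\chi_j)_LA_j,\qquad S\doteq\sum_j(\chi_j)_L\sigma_j,$$
and define $z,S^*$ in the same way from $Z$ and the adjoint correctors. We also set
$$B_\pm(v,\varphi)\doteq\av{\nabla v:\nabla\varphi}\pm\av{(U_L\cdot\nabla)v\cdot\varphi},\qquad\text{so that}\quad B_+(v,\varphi)=B_-(\varphi,v).$$
The symbol $o(1)$ stands for quantities, independent of the test function, that almost surely tend to zero when first $L\to\infty$ and then $h\to0$. The numbers $n$ and $\Rey$ stay fixed.

\begin{proposition}\label{carrier}
Almost surely, for small $h$ and large $L$, there is $\tilde y\in\V$ with the following properties, where $\tilde y'\doteq\tilde y-Y_L$ and $d\doteq y-\tilde y$. The field $\tilde y'$ is the curl of a field that is compactly supported in $L\Omega$ and bounded in $\|\cdot\|_2$ as $L\to\infty$. For all $\varphi\in\V$,
\begin{gather}
\big\||\tilde y'|\,\varphi\big\|_2\lesssim\Lambda\|\nabla\varphi\|_2,\label{LH}\\
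\|d\|_2^2+\|\nabla d\|_2^2+\|d\|_4^4\lessapprox ns^2+o(1),\qquad\|\nabla\tilde y\|_2^2+\|\tilde y'\|_4^4\lesssim n+o(1),\label{size}\\
B_+(y,\varphi)=\kappa^2\av{Y_L\cdot\varphi}-\av{S:\nabla\varphi}+o(1)\|\nabla\varphi\|_2,\qquad\|S\|_2^2\lesssim ns^2+o(1).\label{res}
\end{gather}
There is $\tilde z\in\V$ such that the same holds for $z$, $\tilde z'\doteq\tilde z-Z_L$ and $d^*\doteq z-\tilde z$, with $B_-,Z,S^*$ in \eqref{res} and with $\|S^*\|_2^2\lesssim n\delta_*+o(1)$.
\end{proposition}

\begin{proof}
The two constructions are identical, so we treat $y$.

\underline{Step 1: the voids.} Put
$$\check A\doteq\sum_j(\chi_j)_L\zeta_jA_j,\qquad\check y\doteq Y_L+\curl\check A .$$
Since $A_j=0$ when $e_j=0$, the supports of $\check A$ and $Y_L$ are at distance of order $L$ from the walls. For large $L$ we have $N_Q(\check A)\lesssim\Lambda$ on every cube $Q$, and $\check A=0$ on $Q$ unless $Q$ contains a particle. On a cube that does contain one, the Sobolev inequality and the vanishing of $\varphi$ on a unit ball give
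$$\|\varphi-\varphi_Q\|_{L^6(Q)}+|\varphi_Q|\lesssim\|\nabla\varphi\|_{L^2(Q)},$$
where $\varphi_Q$ is the mean of $\varphi$ over $Q$. Since the norms of $\curl\check A$ in $L^2(Q)$ and $L^3(Q)$ are $\lesssim\Lambda$, we obtain
\begin{equation}\label{LH1}
\big\||\curl\check A|\,\varphi\big\|_2\lesssim\Lambda\|\nabla\varphi\|_2 .
\end{equation}
By Proposition \ref{corrector}(iv), the inequality $|Q|^{-1}\le n$ and the ergodic theorem, $y-\check y$ obeys the bound claimed for $d$.

\underline{Step 2: the clusters.} A \emph{cluster} $\mathcal C$ is a connected component of $\bigcup_{x\in\Pi_L}B(x,2)$. Let $m=m(\mathcal C)$ be its number of centres. By \eqref{tree} and the Borel-Cantelli lemma, for large $L$ all clusters satisfy $m\le1+5\log L/|\log(C_0n)|$. In particular they lift to $\R^3$, and $e^{12m}\le L^{1/2}$ because $n$ is small. Set
$$M_{\mathcal C}\doteq\|\check y\|_{H^1(B(x,1))}\quad\text{if $x$ is the only centre of $\mathcal C$},\qquad
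M_{\mathcal C}\doteq1+\max_{x\in\Pi_L\cap\mathcal C}\|\nabla\check A\|_{H^1(B(x,2))}\quad\text{if }m\ge2 .$$
In both cases $M_{\mathcal C}\lesssim\Lambda$. There is a field $\Psi_{\mathcal C}$ on $\mathcal C$ whose curl equals $\check y$ on the particles of $\mathcal C$, and such that
\begin{equation}\label{pot}
\|\Psi_{\mathcal C}\|_{L^\infty(\mathcal C)}\lesssim mM_{\mathcal C},\qquad\|\nabla\Psi_{\mathcal C}\|_{H^1(B(x,2))}\lesssim M_{\mathcal C}\quad\text{for each centre }x .
\end{equation}
Indeed, a divergence-free $H^1$ field on the unit ball has a vector potential of comparable $H^2$ norm \cite{CM}. If $m=1$, we extend such a potential to $\mathcal C$. If $m\ge2$, we pick a centre $x_0$ and set
$$\Psi_{\mathcal C}(x)\doteq\check A(x)-\check A(x_0)+\int_0^1t\,Y_L(x_0+t(x-x_0))\,dt\times(x-x_0).$$
Then $\curl\Psi_{\mathcal C}=\check y$ on all of $\mathcal C$, and \eqref{pot} follows from Morrey's inequality along a chain of at most $m$ balls. If $\mathcal C$ misses the supports of $Y_L$ and $\check A$, we take $\Psi_{\mathcal C}=0$.

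Let $\varrho$ be Stein's regularized distance to $K_L$ \cite[Chapter VI]{Stein}. We normalize it so that $2\dist(\cdot,K_L)\le\varrho\lesssim\dist(\cdot,K_L)$; it satisfies $|\nabla\varrho|+\varrho|\nabla^2\varrho|\lesssim1$. On $\mathcal C$ put $\eta_{\mathcal C}\doteq\eta(m^{-1}\log\varrho)$, where $\eta$ is a fixed smooth function equal to $1$ on $[-\infty,-1]$ and to $0$ on $[0,\infty)$. Then $\eta_{\mathcal C}$ equals one near the particles, has compact support in $\mathcal C$, and satisfies
$$|\nabla\eta_{\mathcal C}|\lesssim\frac1{m\dist(\cdot,K_L)},\qquad|\nabla\eta_{\mathcal C}|+|\nabla^2\eta_{\mathcal C}|\lesssim e^{2m}.$$
We define
$$\tilde y\doteq\check y-\sum_{\mathcal C}\curl(\eta_{\mathcal C}\Psi_{\mathcal C})\in\V .$$

\underline{Step 3: proof of \eqref{LH}.} By \eqref{pot}, $|\nabla\eta_{\mathcal C}\times\Psi_{\mathcal C}|\lesssim\Lambda/\dist(\cdot,K_L)$, whatever the size of the cluster. These terms are thus controlled by \eqref{hardy}. The field $\sum_{\mathcal C}\eta_{\mathcal C}\curl\Psi_{\mathcal C}$ has $L^3$ norm $\lesssim\Lambda$ on each unit cube. A unit cube that meets its support is at bounded distance from a particle. Hence the $L^6$ norm of $\varphi$ on that cube is bounded by the $L^2$ norm of $\nabla\varphi$ on a fixed dilate of it. Summing over the unit cubes and adding \eqref{LH1} gives \eqref{LH}.

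\underline{Step 4: proof of \eqref{size}.} By \eqref{pot}, $\|\eta_{\mathcal C}\Psi_{\mathcal C}\|_{H^2}\lesssim e^{3m}M_{\mathcal C}$. The supports are disjoint. So the bound on $d$, and the one on the potential of $\tilde y'$, follow from
\begin{equation}\label{sum}
L^{-3}\sum_{\mathcal C}e^{12m}\big(M_{\mathcal C}^2+M_{\mathcal C}^4\big)\lessapprox ns^2+o(1).
\end{equation}
There are $O(L^2)$ clusters within distance $4$ of the faces of the fundamental cube, and they contribute $O(\Lambda^4L^{-1/2})$. All the others are clusters of $\Pi$.

The single particles that do not lie in one of the sets $\{(\chi_j)_L=1\}$ contribute $O(h\Lambda^4)$. On the remaining single particles,
$$\check y=X_j+(Y_L-e_j)-\curl((1-\zeta_j)A_j).$$
Their contribution is $\lessapprox ns^2+o(1)$, by the ergodic theorem, the Mecke formula and Proposition \ref{corrector}(iii)-(iv).

Finally, assign each cluster with $m\ge2$ to the unit lattice cube containing a centre at which the maximum in $M_{\mathcal C}$ is attained. Then $M_{\mathcal C}\lesssim1+N_B(A_j)$, where $B$ is the concentric ball of radius $4$ and $LO_j$ contains the centre of $B$. We apply the ergodic theorem, H\"older's inequality, \eqref{tree} and the moment bounds for $N_B(A_j)$. In the limit, these clusters contribute at most a constant times
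$$\sum_{m\ge2}e^{12m}(C_0n)^{(1-\eps)m}\lesssim n^{2-2\eps}\lessapprox ns^2 .$$
This proves \eqref{sum}. Moreover,
\begin{equation}\label{local}
y-Y_L=\sum_j(\chi_j)_L(X_j-e_j)+O(L^{-1}),\qquad\nabla y=\sum_j(\chi_j)_L\nabla X_j+O(L^{-1}),
\end{equation}
in the norms $\|\cdot\|_4$ and $\|\cdot\|_2$ respectively. The second bound in \eqref{size} now follows from Proposition \ref{corrector}(i).

\underline{Step 5: proof of \eqref{res}.} Write $\approx$ for equality up to $o(1)\|\nabla\varphi\|_2$. By \eqref{hardy}, terms of size $L^{-1}\|\varphi\|_2$ are negligible. We use \eqref{local} and the fact that $|U-b_j|=O(h)$ on $O_j$, and find
\begin{align*}
\av{\nabla y:\nabla\varphi}&\approx\sum_j\av{\nabla X_j:\nabla((\chi_j)_L\varphi)},\\
\av{(U_L\cdot\nabla)y\cdot\varphi}&\approx-\av{(U_L\cdot\nabla)\varphi\cdot(y-Y_L)}\approx\sum_j\av{(b_j\cdot\nabla)X_j\cdot(\chi_j)_L\varphi}.
\end{align*}
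Now test \eqref{eqX} with $(\chi_j)_L\varphi$. The measure $\mathfrak f_j$ drops out, and the pressure term is negligible because $\nabla\cdot\varphi=0$. Hence
$$B_+(y,\varphi)\approx\kappa^2\sum_j\av{(\chi_j)_Le_j\cdot\varphi}-\av{S:\nabla\varphi}.$$
Since $\sum_j\chi_je_j\to Y$ in $L^3$, the bound on $\|\varphi\|_{3/2}$ in \eqref{hardy} gives \eqref{res}. The bound on $S$ comes from \eqref{eqX}.
\end{proof}

\section{Uniform bounds and proof of the homogenization result}\label{proofs}

By Lemma \ref{approx} we may let $U=\Rey\,Y$ run through a sequence in $\mathcal H_c$ that tends to $U_0$ in $L^3$, is bounded by $2\,\Rey$, and has the same fluxes as $U_0$. From now on the symbol $o(1)$ includes, as a third and last limit, $U\to U_0$. For $v\in\V$ we write
$$\tilde u\doteq\Rey\,\tilde y,\qquad\tilde u'\doteq\tilde u-U_L,\qquad w\doteq v-\tilde u\in\V,\qquad v'\doteq\tilde u'+w .$$
The left-hand side of \eqref{weak} is then
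$$\mathcal N(v,\varphi)\doteq B_+(v,\varphi)+\av{(v'\cdot\nabla)v\cdot\varphi}.$$
Since $\tilde y'$ and $\tilde z'$ are curls, Proposition \ref{carrier} shows that, for every smooth $G$,
\begin{equation}\label{curls}
\av{\tilde y'\cdot G_L}\to0,\qquad\av{\tilde z'\cdot G_L}\to0\qquad\text{as }L\to\infty .
\end{equation}
Both averages vanish exactly when $G=g_k$. In particular, $\tilde u$ has the same fluxes as $U_0$.

\subsection{Boundary-value problems at finite size: uniform bounds}

\begin{proposition}\label{coercive}
There is $\alpha\lessapprox n^{1/2}\Rey\,s+o(1)$ such that, for large $L$ and all $v\in\V$,
\begin{equation}\label{coer}
\mathcal N(v,w)-\av{(f+\textstyle\sum_kp^0_kg_k)_L\cdot w}\ge\frac12\|\nabla w\|_2^2-\alpha\|\nabla w\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{darcy} and \eqref{hardy}, the force term equals $\kappa^2\av{U_L\cdot w}+o(1)\|\nabla w\|_2$. The antisymmetry of the convective term gives
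$$\mathcal N(v,w)=\|\nabla w\|_2^2+B_+(\tilde u,w)+\av{(v'\cdot\nabla)U_L\cdot w}-\av{(v'\cdot\nabla)w\cdot\tilde u'}.$$
By \eqref{size} and \eqref{res},
$$|B_+(\tilde u,w)-\kappa^2\av{U_L\cdot w}|\lessapprox(n^{1/2}\Rey\,s+o(1))\|\nabla w\|_2 .$$
By \eqref{hardy}, the third term is $O(L^{-1/3})(\|\nabla w\|_2+\|\nabla w\|_2^2)$. By \eqref{LH} and \eqref{size}, the last term is bounded by
$$\big(\|\tilde u'\|_4^2+\||\tilde u'|\,w\|_2\big)\|\nabla w\|_2\lesssim(n^{1/2}\Rey^2+o(1))\|\nabla w\|_2+\Rey\,\Lambda\|\nabla w\|_2^2 .$$
Since $\Rey\,\Lambda\le s^{1/2-\eps}$ is small, \eqref{coer} follows.
\end{proof}

For a weak solution of either problem, the left-hand side of \eqref{coer} vanishes: either $p=p^0$, or all the fluxes of $w$ are zero. Therefore every weak solution satisfies
\begin{equation}\label{wbound}
\|\nabla w\|_2\le2\alpha\lessapprox n^{1/2}\Rey\,s+o(1).
\end{equation}
Together with \eqref{size}, this gives the bound in Theorem \ref{main}(i). Inequality \eqref{coer} is also the a priori estimate needed for the usual Galerkin construction \cite[Chapter IX]{Galdi}. It is applied to $w$ in $\V$ or, for the flux problem, in the subspace of fields with zero fluxes, where the $p_k$ arise as Lagrange multipliers. This proves Theorem \ref{main}(i).

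\subsection{Proof of Theorem \ref{main}(ii)}

We claim that, for all $v\in\V$,
\begin{equation}\label{drag}
\begin{aligned}
&\Big|\mathcal N(v,\tilde z)-\kappa^2\av{Z_L\cdot v}-\kappa^2\int_\Omega\K(|U_0|)U_0\cdot Z\Big|\\
&\qquad\lessapprox n\,\Rey\,\mathcal E+n^{1/2}\big(\delta_*^{1/2}+\Rey\,\Lambda\big)\|\nabla w\|_2+\Lambda\|\nabla w\|_2^2+o(1)\big(1+\|\nabla w\|_2^2\big).
\end{aligned}
\end{equation}
To see this, we estimate the three terms of
$$\mathcal N(v,\tilde z)=\Rey\,B_+(\tilde y,\tilde z)+B_-(\tilde z,w)+\av{(v'\cdot\nabla)v\cdot\tilde z}.$$

Firstly, bilinearity gives
$$B_+(\tilde y,\tilde z)=B_+(y,\tilde z)+B_-(z,\tilde y)-B_+(y,z)+B_+(d,d^*).$$
As $\tilde y,\tilde z\in\V$, we may apply \eqref{res} to the first two terms. With \eqref{curls} we obtain
\begin{align*}
B_+(\tilde y,\tilde z)={}&2\kappa^2\int_\Omega Y\cdot Z-\big[B_+(y,z)+\av{S:\nabla z}+\av{S^*:\nabla y}\big]\\
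&+\av{S:\nabla d^*}+\av{S^*:\nabla d}+B_+(d,d^*)+o(1).
\end{align*}
By \eqref{size}, \eqref{res} and \eqref{amplitude}, the second line is $\lessapprox ns\delta_*^{1/2}+o(1)\lesssim n\mathcal E+o(1)$ in absolute value. By \eqref{local} and the ergodic theorem, the bracket is, up to $o(1)$, a Riemann sum of the expectations in \eqref{bilinear}. Hence
$$\Big|\Rey\,B_+(\tilde y,\tilde z)-\kappa^2\int_\Omega(1+\K(|U|))U\cdot Z\Big|\lessapprox n\,\Rey\,\mathcal E+o(1).$$

Secondly, \eqref{size} and \eqref{res} for $z$ give
$$|B_-(\tilde z,w)-\kappa^2\av{Z_L\cdot w}|\lessapprox\big(n^{1/2}\delta_*^{1/2}+o(1)\big)\|\nabla w\|_2,$$
and $\av{Z_L\cdot w}=\av{Z_L\cdot v}-\int_\Omega U\cdot Z+o(1)$ by \eqref{curls}.

Thirdly, the terms $\av{(v'\cdot\nabla)U_L\cdot\tilde z}$ and $\av{(v'\cdot\nabla)v'\cdot Z_L}=-\av{(v'\cdot\nabla)Z_L\cdot v'}$ are $O(L^{-1/3})(1+\|\nabla w\|_2^2)$, by \eqref{hardy}. What remains of the convective term is
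$$\Rey^2\av{(\tilde y'\cdot\nabla)\tilde y'\cdot\tilde z'}+\av{(\tilde u'\cdot\nabla)w\cdot\tilde z'}+\av{(w\cdot\nabla)v'\cdot\tilde z'}.$$
In the first average we replace $\tilde y',\tilde z'$ by $y-Y_L$ and $z-Z_L$. By \eqref{size} and H\"older's inequality with exponents $4,2,4$, this costs $\lessapprox ns^{1/2}+o(1)$. By \eqref{local} and \eqref{trilinear}, the first term is therefore $\lessapprox n\,\Rey^2s^{1/2}+o(1)$. The second term is $\lesssim(n^{1/2}\Rey+o(1))\|\nabla w\|_2$. By \eqref{LH} for $\tilde z'$, the third is
$$\lesssim\Lambda\|\nabla w\|_2\big(n^{1/2}\Rey+\|\nabla w\|_2+o(1)\big).$$
This proves \eqref{drag}.

Now let $(v^L,p^L)$ be weak solutions. By \eqref{wbound} and \eqref{amplitude}, the right-hand side of \eqref{drag} is $\lessapprox n\,\Rey\,\mathcal E+o(1)$. By \eqref{weak} and \eqref{curls},
$$\mathcal N(v^L,\tilde z)=\int_\Omega\Big(f+\sum_kp_k^Lg_k\Big)\cdot Z+o(1).$$
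We conclude that
\begin{equation}\label{final}
\limsup_{L\to\infty}\left|\int_\Omega\Big(\kappa^2v^L(L\,\cdot)+\kappa^2\K(|U_0|)U_0-f-\sum_kp^L_kg_k\Big)\cdot Z\right|\lessapprox n\,\Rey\,\mathcal E .
\end{equation}
No term $o(1)$ remains, because the left-hand side depends neither on $h$ nor on $U$. Almost surely, \eqref{final} holds for all $Z$ in a countable family that is uniformly dense in $\{Z\in\mathcal H_c:|Z|\le2\}$.

The fields $v^L(L\,\cdot)$ are bounded in $L^{3/2}$, by part (i) and \eqref{hardy}. Applying \eqref{final} to $M$ fields $Z$ with independent flux vectors shows that $p^L$ is bounded. Let $(u,p)$ be a weak accumulation point. Along the corresponding subsequence $w(L\,\cdot)\rightharpoonup u-U$, so \eqref{sharp} and \eqref{wbound} give $\|u-U_0\|_{L^2}\lessapprox s\,\Rey$. In particular $u\in\mathcal H$. We pass to the limit in \eqref{final}, and then use density and Lemma \ref{approx}. This yields \eqref{law} with $\K(|U_0|)U_0$ in place of $\K(|u|)u$. Finally, $\K(0)=\kappa$ and $0\le\K'\le3/8$, so that
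$$\int_\Omega\big|\K(|u|)u-\K(|U_0|)U_0\big|\lesssim\int_\Omega(s+|u-U_0|)|u-U_0|\lessapprox s^2\Rey .$$
This completes the proof. \qed

\subsection{Proof of Theorem \ref{unsteady}}

Subtract from the energy inequality the weak formulation tested with the time-independent field $\tilde u$. Since \eqref{coer} holds for every element of $\V$, we obtain
$$\tfrac12\|w(T)\|_2^2+\int_0^T\Big(\tfrac12\|\nabla w\|_2^2-\alpha\|\nabla w\|_2\Big)dt\le\tfrac12\|w(0)\|_2^2 .$$
Hence $\|v(T)\|_2=O(T^{1/2})$ and $\limsup_{T\to\infty}T^{-1}\int_0^T\|\nabla w\|_2^2\,dt\le4\alpha^2$. In particular, mean flows exist and satisfy \eqref{wbound}.

Next, test the equation with $\tilde z$ and average over $[0,T]$. The time derivative contributes $O(T^{-1/2})$. Estimate \eqref{drag} holds at almost every time, and its right-hand side is a quadratic polynomial in $\|\nabla w\|_2$. Letting $T\to\infty$ therefore gives \eqref{final} for the mean flows. The rest of the proof is unchanged. \qed

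\appendix
\section{Appendix}

\subsection{The Oseen-Brinkman flow around a single particle}

\begin{lemma}\label{kernel}
The kernels \eqref{kernels} satisfy, for every ball $B$ of radius $4$,
\begin{gather}
\|\nabla W\|_{L^2}+\|W\|_{L^4}+\|W\|_{L^\infty}\lesssim1,\qquad\|W\|_{L^3}\lesssim\lambda,\qquad\|W\|_{L^2}^2\lesssim\min\Big\{\frac1\kappa,\frac1\delta,\frac\lambda{|b|}\Big\},\label{W1}\\
\|R\|_{L^\infty}+\|\nabla R\|_{L^2(B_1)}\lesssim s\lambda,\qquad\|\nabla R\|_{L^2}+\|R\|_{L^6}\lesssim s^{1/2},\label{W2}\\
N_{\R^3}(a)\lesssim\|W\|_{H^1},\qquad N_B(a)\lesssim1 .\label{W3}
\end{gather}
For the direct choice of the parameters,
\begin{equation}\label{W4}
\Big(\int R\,d\mu\Big)e=\K(|b|)e+O(s^2).
\end{equation}
\end{lemma}

\begin{proof}
Directly from \eqref{kernels},
\begin{equation}\label{symbols}
|\hat W|\lesssim\frac{\mathbf 1_{\{|k|\ge\delta\}}}{(|k|^2+\kappa^2)(1+|k|)},\qquad|\hat R|\lesssim\frac{\min\{1,s/|k|\}}{|k|^2(1+|k|)},\qquad(s^2+|k|)|\hat a|\lesssim|\hat W| .
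\end{equation}
For the local norms, split the symbols at $|k|=1$, and estimate the low frequencies in $L^\infty$ and the high ones in $L^2$. With the Plancherel, Hausdorff-Young and Sobolev inequalities, and with $|W|\le|\psi|+|R|$, this gives all of \eqref{W1}-\eqref{W3} except the bound $\lambda/|b|$. For that one, polar coordinates give
$$\|W\|_{L^2}^2\lesssim\int_{s^2}^\infty\int_{-1}^1\frac{dc\,d\xi}{(1+\xi^2)(\xi^2+|b|^2c^2)}\le\frac{\pi}{|b|}\int_{s^2}^\infty\frac{d\xi}{\xi(1+\xi^2)}\lesssim\frac\lambda{|b|}.$$

To prove \eqref{W4}, let $\Gamma(k)$ be the real part of $|k|^{-2}-(|k|^2+ib\cdot k+\kappa^2)^{-1}$, that is,
$$\Gamma(k)=\frac{\kappa^2(|k|^2+\kappa^2)+(b\cdot k)^2}{|k|^2\big((|k|^2+\kappa^2)^2+(b\cdot k)^2\big)}\lesssim\frac{s^2}{|k|^4}.$$
The imaginary part is odd, and removing $\theta$ costs $O(\delta)=O(s^2)$. Hence
$$\int R\,d\mu=\frac{6\pi}{(2\pi)^3}\int\hat\mu^2\,\Gamma P\,dk+O(s^2)=\frac{6\pi}{(2\pi)^3}\int\Gamma P\,dk+O(s^2),$$
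where we used $1-\hat\mu^2\lesssim\min\{|k|^2,1\}$. By axial symmetry, $b$ is an eigenvector of the last matrix. For real $\beta$ one has
$$\int_0^\infty\frac{\xi^2\,d\xi}{(\xi^2+\kappa^2)^2+\beta^2\xi^2}=\int_0^\infty\frac{\kappa^2\,d\xi}{(\xi^2+\kappa^2)^2+\beta^2\xi^2}=\frac{\pi}{2\sqrt{4\kappa^2+\beta^2}} .$$
With $t=|b|$ and $\beta=tc$, the eigenvalue is therefore
$$\frac34\int_{-1}^1(1-c^2)\frac{2\kappa^2+t^2c^2}{\sqrt{4\kappa^2+t^2c^2}}\,dc=\frac34\int_{-1}^1(1-c^2)\frac{d}{dc}\Big(c\sqrt{\kappa^2+\tfrac14t^2c^2}\Big)dc=\K(t).\qedhere$$
\end{proof}

\subsection{Poisson integrals and clusters}\label{poisson}

We recall some facts from \cite[Chapters 4 and 12]{LP}. The Mecke formula states that
$$\E\sum_{y\in\Pi}G(y,\Pi)=n\int\E\,G(y,\Pi\cup\{y\})\,dy,$$
and likewise for sums over tuples of distinct points. For integrable kernels, not necessarily symmetric, put
\begin{equation}\label{I}
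\begin{aligned}
I_1(F)&\doteq\sum_{y\in\Pi}F(y)-n\int F,\\
I_2(F)&\doteq\sum_{y\neq y'\in\Pi}F(y,y')-n\sum_{y\in\Pi}\int\big(F(y,x)+F(x,y)\big)dx+n^2\iint F .
\end{aligned}
\end{equation}
These variables are centred, $I_1$ is orthogonal to $I_2$, and
\begin{equation}\label{iso}
\E[I_1(F)I_1(G)]=n\int FG,\qquad\E|I_2(F)|^2\le2n^2\|F\|_{L^2}^2,\qquad\E[I_1(F)I_1(G)I_1(H)]=n\int FGH .
\end{equation}
The first two relations extend $I_1$ and $I_2$ to square-integrable kernels.

More generally, the expectation of a product of such integrals is given by the diagram formula \cite[Theorem 12.7]{LP}. It is a sum over the partitions of all the variables into blocks of size at least two, where no block contains two variables of the same kernel. The variables in each block are identified and integrated against $n\,dy$.

\begin{lemma}\label{moments}
Let $F$, with values in a Hilbert space, and $G$, scalar, be bounded and integrable on $\R^3$. For even $m$ put $[F]_m\doteq\max_{2\le\beta\le m}(n\int\|F\|^\beta)^{1/\beta}$. Then
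$$\E\|I_1(F)\|^m\le C_m[F]_m^m,\qquad\E\big\|I_2\big(F(y)G(y-y')\big)\big\|^m\le C_m[F]_m^m[G]_m^m .$$
\end{lemma}

\begin{proof}
Write the $m$-th power of the norm as a product of $m/2$ inner products, apply the diagram formula, and bound the inner products of the kernels by their norms. Each diagram is then an integral of $m$ nonnegative factors, in which every variable appears in $\beta$ factors for some $2\le\beta\le m$. Integrate the variables in increasing order of $\beta$, using each time H\"older's inequality with $\beta$ equal exponents.

For $I_1$ this gives the claim. For $I_2$, each factor $\|F(y)\||G(y-y')|$ is replaced by a mixed norm whose inner exponent is the smaller one. By Minkowski's inequality, this is at most the mixed norm in which $y'$ is integrated first, and the latter is at most $[F]_m[G]_m$.
\end{proof}

Matrix kernels are handled entry by entry. In the applications, $F(y)$ is a translate of a kernel restricted to a set $D$. Then $n\int\|F\|^2$ is $n|D|$ times the squared norm of that kernel on $\R^3$.

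Finally, a cluster with at least $m$ centres contains, through any given centre, a tree on $m$ centres whose edges are shorter than $4$. There are $m^{m-2}$ labelled trees on $m$ vertices. So the Mecke formula gives, both in $\R^3$ and in $\T_L$,
\begin{equation}\label{tree}
\Pr\big(\text{a given unit cube contains a centre of such a cluster}\big)\le\frac{m^{m-2}}{(m-1)!}\,n^m|B(0,4)|^{m-1}\le(C_0n)^m,
\end{equation}
with an absolute constant $C_0$.

\end{document}
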